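# Isomorphism of minor-free graphs is in NC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weisfeiler–Leman algorithm of dimension $h^{O(1)}$ identifies every $n$-vertex $K_h$-minor-free graph within $h^{O(1)}\log n$ rounds. Consequently, on every proper minor-closed class, isomorphism is in $\mathsf{TC}^1$ and canonical labelling is in $\mathsf{TC}^2$. This answers questions of Grohe and Kiefer, and gives the first polynomial bound on the Weisfeiler–Leman dimension of $K_h$-minor-free graphs.

## 1. Introduction

Graphs are finite and simple, and may be vertex-coloured. *Counting logic* is first-order logic with the quantifiers $\exists^{\ge m}$. A sentence *identifies* $G$ if its models are exactly the graphs isomorphic to $G$. If such a sentence has $k$ variables and quantifier depth $r$, then $r$ rounds of the $k$-dimensional Weisfeiler–Leman algorithm (WL) distinguish $G$ from every non-isomorphic graph [CFI].

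**Theorem 1.** There is a polynomial $f$ such that every $K_h$-minor-free graph on $n\ge2$ vertices is identified by a sentence of counting logic with at most $f(h)$ variables and quantifier depth at most $f(h)\log n$.

**Theorem 2.** For every fixed $h$, isomorphism of $K_h$-minor-free graphs is in logspace-uniform $\mathsf{TC}^1$, and canonical labellings of these graphs can be computed in logspace-uniform $\mathsf{TC}^2$.

### Previous results

*Algorithms.* Isomorphism of $K_h$-minor-free graphs is in polynomial time for fixed $h$ [Po]. It can be decided in time $n^{\operatorname{polylog}h}$ [GNW] and is fixed-parameter tractable [LPPS]. These algorithms are sequential. Logspace algorithms are known for planar graphs [DLNTW], graphs excluding $K_5$ or $K_{3,3}$ [DNTW], bounded genus [EK] and bounded treewidth [ES]. To our knowledge, no $\mathsf{NC}$ algorithm was known for a general excluded minor.

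*Rounds.* Constant dimension and $O(\log n)$ rounds were known to suffice for bounded treewidth [GV], planar graphs [Ve, GK21] and bounded rank-width [LRS]. Grohe and Kiefer [GK21, §6] posed bounded genus and excluded minors as open cases. The latter question is repeated in [BGKO]. Theorem 1 settles both.

*Dimension.* Grohe [Gr] proved that the dimension is bounded in terms of $h$, without a logarithmic bound on the rounds. The resulting bounds are described as "astronomic" in [GK19], which proves the bound $4g+3$ for Euler genus $g$. Theorem 1 is therefore new even if the rounds are ignored.

For fixed dimension, $\Omega(\log n)$ rounds are needed to distinguish $C_{2n}$ from two copies of $C_n$. Dimension $\Omega(h)$ is needed already for graphs with fewer than $h$ vertices [CFI]. We do not optimize the degree of $f$.

### Method

We start from the idea of Levet, Rombach and Sieger [LRS], who build on [GN]. They descend a balanced decomposition that need not be canonical or efficiently computable. Its cuts are large, but a few pebbles specify each of them. Checks that cost $O(\log n)$ rounds are paid for only once, because a failed check ends the game.

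We apply this idea to separators in which *every vertex* is definable from a few parameters (Section 2). The main work is to find such separators in minor-free graphs. After cleaning a near-embedding (Section 3), we show that electrical measurements determine each surface vertex on a shortest path to the vortices (Section 4). A few such paths form a separator (Section 5).

The sign argument in Section 4 is modelled on van der Holst [vdH] and on Tutte's spring theorem [Tu], which was applied to WL in [KPS]. Using the union of all shortest paths in place of a single path comes from [Gr, GK19].

Throughout, **bounded** means at most a fixed polynomial in $h$. We write $\log n$ for $\lceil\log_2 n\rceil$, and $N(S)$ for the set of vertices outside $S$ that have a neighbour in $S$.

## 2. Pinned sets and the descent

Let $G$ have $n$ vertices. A unary or binary relation is *$c$-definable over* a tuple $\bar a$ of at most $c$ vertices if it is defined in $G$ by a counting formula of depth at most $c\log n$ that uses three variables besides the parameters $\bar a$. The formula may depend arbitrarily on $G$. A matrix indexed by vertices is $c$-definable if all its level sets are, over one tuple.

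A set $S$ is *$c$-pinned* if all singletons $\{x\}$ with $x\in S$ are $c$-definable over one tuple. We say *definable* and *pinned* when $c$ is bounded.

**Lemma 3.** Each of the following operations needs no new parameters and adds $O(\log n)$ to the depth:

- passing from a set $U$ to the distance function of $G-U$;
- multiplying two matrices;
- inverting a nonsingular matrix indexed by a definable set.

*Proof.* Distances are defined by repeatedly halving a path and reusing variables. The entry $(\Phi\Psi)(x,y)$ is determined by the number of $z$ that give each pair of values $(\Phi(x,z),\Psi(z,y))$. So a product costs one quantifier, and each power $\Phi^j$ with $j<n$ costs at most $\log n$. By Cayley–Hamilton, $\Phi^{-1}$ is a linear combination of these powers. Its level sets are therefore Boolean combinations of theirs. ∎

Thus boundedly many such steps, with boundedly many parameters in total, give a definable result. Bounded sets are pinned, as are subsets and bounded unions of pinned sets. If $W$ is definable, a set pinned in $G[W]$ is pinned in $G$, by relativizing quantifiers.

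**Proposition 4.** If $G$ has a tree decomposition with $c$-pinned bags, then a sentence with $4c+5$ variables and depth $O(c\log n)$ identifies $G$.

*Proof.* Let $(\mathcal T,\beta)$ be the decomposition. After contracting edges between nested bags, $|\mathcal T|\le n$. For each bag, fix parameters and formulas defining its elements. For a set $Q$ of at most four vertices of $\mathcal T$, let $\beta(Q)$ be the union of their bags and $\bar a_Q$ the concatenation of their parameters.

Write $\equiv_r$ for agreement on formulas with $4c+5$ variables and depth $r$. We use the standard fact [He] that if $(G,\bar a)\equiv_{r+1}(H,\bar a')$ and $|\bar a|<4c+5$, then some bijection $\sigma$ satisfies $(G,\bar a,y)\equiv_r(H,\bar a',\sigma(y))$ for all $y$.

Let $H$ have $n$ vertices. For a suitable $q=O(c\log n)$, the relation $(G,\bar a_Q)\equiv_q(H,\bar a'_Q)$ forces each defining formula to have a unique solution in $H$. These solutions give a partial isomorphism $\pi:\beta(Q)\to V(H)$. Take $q$ large enough to also express reachability after deleting any of these vertices, and adjacency of the resulting components to them.

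A *region* is a subtree $\mathcal T'$ with $|N(\mathcal T')|\le2$. Let $B$ consist of a centroid of $\mathcal T'$ and, if $\mathcal T'$ has two neighbours, the median of these neighbours and the centroid. Every component of $\mathcal T'-B$ is then a region of at most half the size. Put $r_j=q+j(2c+1)$.

**Claim.** Let $\mathcal T'$ be a region with $|\mathcal T'|<2^j$, and let $Q=N(\mathcal T')$. Let $C$ be a component of $G-\beta(Q)$ that meets only bags of $\mathcal T'$, and let $x\in C$. Suppose that
$$(G,\bar a_Q,x)\equiv_{r_j}(H,\bar a'_Q,x').$$
Then $\pi$ extends to a partial isomorphism mapping $C$ onto the component $C'$ of $x'$ in $H-\pi\beta(Q)$.

We use induction on $j$; the case $j=0$ is vacuous. Put $Q^+=Q\cup B$. Choose responses in $H$ to the at most $2c$ new parameters, and then a bijection $\sigma$ as above with remaining depth $r_{j-1}$. This extends $\pi$ to $\beta(Q^+)$. By the choice of $q$, the map $\pi$ sends $C\cap\beta(Q^+)$ onto $C'\cap\pi\beta(Q^+)$, and $\sigma$ sends the rest of $C$ onto the rest of $C'$.

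Take $y\in C\setminus\beta(Q^+)$. Let $D$ be its component in $G-\beta(Q^+)$, and let $D'$ be the component of $\sigma(y)$ in $H-\pi\beta(Q^+)$. The bags meeting $D$ lie in one component $\mathcal T''$ of $\mathcal T'-B$. Hence $N(D)\subseteq\beta(Q'')$, where $Q''=N(\mathcal T'')\subseteq Q^+$. This statement has depth at most $q$, so also $N(D')\subseteq\pi\beta(Q'')$.

Now forget everything except $\bar a_{Q''}$ and $y$. Induction gives an isomorphism $D\to D'$ compatible with $\pi$ on $\beta(Q'')$, and therefore on $\beta(Q^+)$.

So $\sigma$ preserves the isomorphism type, relative to $\pi$, of the component containing a vertex. Components of equal type have equal size, so each type occurs equally often in $C$ and $C'$. Matching the components proves the claim.

Finally, let $j=\log n+1$ and suppose $G\equiv_{r_j+1}H$. The claim for $\mathcal T'=\mathcal T$ and the same counting argument give $G\cong H$. Only finitely many sentences are inequivalent on $n$-vertex graphs, so a single sentence suffices. ∎

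It remains to show that every $K_h$-minor-free graph has a tree decomposition with pinned bags.

## 3. Frames

### 3.1 Cited facts

Surfaces are closed and connected, genus means Euler genus, and drawings have no crossings. A *noose* is a simple closed curve that meets the drawn graph only in vertices. A drawing is *cellular* if all its faces are open discs. We use these standard facts about a surface $\Sigma$ of genus $g$ (see [MT]).

- **(S1)** Cutting along a noncontractible simple closed curve and capping the holes gives one or two surfaces of smaller genus.
- **(S2)** A connected drawn graph is noncellular if and only if a nonseparating simple closed curve avoids it. This holds if and only if some nonzero class in $H^1(\Sigma;\mathbb F_2)\cong\mathbb F_2^g$ vanishes on all its cycles.
- **(S3)** If a 3-connected drawn graph has no noncontractible noose with at most two vertices, its faces are discs bounded by induced cycles. Two of these cycles meet in nothing, one vertex or one edge.
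- **(S4)** If $K_{3,m}$ can be drawn in $\Sigma$, then $m\le2g+2$.

The *torso* of a bag in a tree decomposition is the graph induced on the bag, with its intersection with each adjacent bag made a clique.

**Structure theorem** ([RS]; polynomial bounds in [GSW]). There is $\kappa=h^{O(1)}$ such that every $K_h$-minor-free graph has a tree decomposition with the following property. Each torso, after deleting a set $A$ of at most $\kappa$ vertices, is a union $G_0\cup G_1\cup\dots\cup G_\ell$ with $\ell\le\kappa$, where:

- $G_0$ is drawn in a surface of genus at most $\kappa$, and the *vortices* $G_1,\dots,G_\ell$ are pairwise disjoint.
- Each vortex meets $G_0$ in vertices $w_1,\dots,w_r$. They lie in this order on the boundary of a disc whose interior avoids $G_0$ and the other discs.
- That vortex has a path decomposition $(B_1,\dots,B_r)$ with $w_i\in B_i$ and $|B_i|\le\kappa$.

We need [GSW] only for the polynomial dependence on $h$.

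### 3.2 Definition and existence

Fix a $K_h$-minor-free graph $G$ and a set $Z\subseteq V(G)$. A set is *light* if it contains at most $|Z|/2$ vertices of $Z$. No bound in Sections 3 and 4 depends on $Z$.

A *frame* consists of:

- a set $A\subseteq V(G)$;
- a graph $\Gamma$ drawn in a surface $\Sigma$, with at least one *marked* face;
- a partition of $V(\Gamma)$ into a set $X$ of *nodes* and a set of *ports*, with every port on a marked face;
- a *load* $\lambda(z)\subseteq V(G)\setminus A$ for each $z\in V(\Gamma)$.

Nodes will be vertices of $G$, while ports play the role of vortex bags. We say that $z$ *carries* the elements of $\lambda(z)$, and write $\lambda(S)$ for the union of the loads in $S$. Put $Y=\lambda(V(\Gamma))$. A *piece* is a component of $G-A-Y$. A *link* is either the pair of ends of an edge of $G[Y]$, or the neighbourhood in $G-A$ of a piece. We require:

- **(F1)** Each node $x$ is a vertex of $G$, has load $\{x\}$, and is in no other load.
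- **(F2)** The carriers of each $y\in Y$ induce a connected subgraph of $\Gamma$.
- **(F3)** Each link is contained in the load of some clique of $\Gamma$. We say the clique *covers* the link.
- **(F4)** Every piece is light.

The frame is *bounded* if $|A|$, all load sizes, the genus $g$ and the number $p$ of marked faces are bounded.

**Lemma 5.** A bounded frame exists.

*Proof.* In the structure theorem, choose a bag whose removal leaves only light components. Every tree decomposition has such a bag. Take the corresponding set $A$.

Obtain $\Gamma$ from $G_0$ by adding the missing edges $w_iw_{i+1}$ along each vortex disc. Mark the face containing the middle of each disc, or any face if $\ell=0$. The $w_i$ are the ports.

Let $W$ be the set of vertices of the vortices. The torso induces on $W$ a union of a graph of genus at most $\kappa$ and a graph of pathwidth at most $\kappa$. So $W$ can be ordered such that each vertex has $O(\kappa)$ later neighbours in this graph. Let $\lambda(w_i)$ consist of $B_i$ and the later neighbours of its elements. Conditions (F1) and (F4) are immediate.

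For $y\in W$, let $I_y$ be the path of ports $w_i$ with $y\in B_i$. If $y$ and $y'$ are adjacent in the torso, then $I_y$ and $I_{y'}$ meet or are adjacent. This gives (F2).

Every link is a clique of the torso. If it avoids $W$, it is a clique of nodes. Otherwise let $y$ be its first vertex in $W$. If the link lies in $W$, any port of $I_y$ covers it. If it also contains nodes, then $y$ is a port adjacent to them in $G_0$, and these nodes together with $y$ cover it. This gives (F3). ∎

### 3.3 Cleaning

Put $s=2\kappa(2\kappa+2)$. A frame with $g\le\kappa$ is *clean* if:

- **(C1)** $\Gamma$ is 4-connected, and every noncontractible noose has at least four vertices.
- **(C2)** Any two adjacent nodes lie in a common link.
- **(C3)** All vertices on marked faces are ports. No face, marked or not, shares vertices with two different marked faces.
- **(C4)** For every set $T$ of at most $s$ nodes, each component of $\Gamma-T$ that contains a port is cellular in $\Sigma$.

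**Lemma 6.** There is a bounded frame that is clean or has $|V(\Gamma)|\le4$.

*Proof.* We describe three operations on frames. When faces merge, the new face is marked if one of its parts was. Parallel edges are discarded.

*Removing* a vertex $z$ deletes it from $\Gamma$ and moves $\lambda(z)$ out of all loads and into $A$. This preserves (F1)–(F4).

*Cutting* applies when $\Gamma$ is connected or empty and avoids a noncontractible simple closed curve. Cut along the curve, cap the holes, keep the surface containing $\Gamma$, and mark the at most two capped faces.

*Absorbing* applies to a connected set $D\subseteq V(\Gamma)$. Let $Y_D$ consist of the vertices of $Y$ carried only by $D$. Let $\tau(D)$ be $Y_D$ together with all pieces adjacent to it. By (F2) and (F3), the neighbourhood of $\tau(D)$ in $G-A$ lies in $\lambda(N(D))$. Also, disjoint nonadjacent sets $D,D'$ have disjoint $\tau(D),\tau(D')$, so at least one of these is light.

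Suppose $\tau(D)$ is light, and delete $D$ from $\Gamma$ without changing $A$. The new pieces lie in $\tau(D)$, so (F4) holds. Each link that is new, or has lost its covering clique, lies in $\lambda(N(D))$. We restore (F2) and (F3) in one of two ways.

- **(A1)** If $|N(D)|\le3$, make $N(D)$ a clique. To draw it, retain from $D$ a minimal tree joining $N(D)$, suppress its vertices of degree two, and perform a $Y$–$\Delta$ exchange if needed. Every remaining port stays on a marked face.
- **(A2)** Suppose (C1) and (C3) hold, $N(D)$ consists of nodes, and $D$ contains a port. Then $D$ contains the whole boundary of a marked face, which we unmark. Turn the vertices of $N(D)$ into ports, each with load $N(D)$, and join them by a path. To draw it, contract $D$ to a point, draw the path around that point, delete the point, and mark the face that contained it.

Neither version increases $p$. While $|V(\Gamma)|>4$, apply the first applicable rule below.

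1. If at most three vertices separate $\Gamma$, absorb by (A1) a resulting component $D$ with $\tau(D)$ light.
2. If a noncontractible noose has at most three vertices, remove them. Absorb components by (A1) until at most one remains, and cut along the noose.
3. If two adjacent nodes lie in no common link, delete their edge. By (F1), condition (F3) survives.
4. If a node lies on a marked face, declare it a port.
5. If a face shares vertices with two marked faces, remove at most two vertices so that these marked faces merge.
6. Suppose $T$ and a component $D$ of $\Gamma-T$ violate (C4). If $\tau(D)$ is light, absorb $D$ by (A2). Otherwise $\tau(D')$ is light for every other component $D'$. In that case remove $T$, absorb these other components by (A1), and cut using (S2).

Each rule lexicographically decreases $(g,\ |V(\Gamma)|+|X|,\ |E(\Gamma)|)$, so the process stops. There are at most $\kappa$ cuts. Only cuts increase $p$, each by at most two. Hence $p$ stays bounded, and rule 5 is used boundedly often. Only rule 5 and the steps involving a cut enlarge $A$, each by at most $s$ loads. New loads have size at most $s$. So the final frame is bounded. ∎

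## 4. Shortest paths are pinned

Fix a bounded clean frame. Let $R$ be the set of nodes that share a face with a port. This section proves the following.

**Proposition 7.** If $P$ is a shortest path in $G-A$ from a node $v$ to $R$, then $V(P)\cap X$ is pinned.

We do not claim that $X$, $R$ or the drawing is definable.

### 4.1 Auxiliary graphs

By (C1), every triangle of $\Gamma$ is contractible and has no vertex on one of its sides, so it bounds a face. A $K_4$ would therefore be the whole graph. Thus cliques of $\Gamma$ have at most three vertices.

**Lemma 8.** $\Gamma[R]$ has a spanning subgraph, the *rim*, with at most $p$ components and maximum degree at most $12p$.

*Proof.* Let $F$ be a marked face. By (S3) and (C3), every other face touching $F$ meets it in a vertex or an edge and has no further ports. The nodes of such a face form a path. Consecutive faces around $F$ share an edge from a port to a node, so these paths have a connected union. Let the rim be the union of these paths over all $F$.

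Suppose a node $x$ shares faces with four ports $w_1,\dots,w_4$, in this order on $F$. There is a noose that crosses $F$ from $w_1$ to $w_3$ and returns through $x$. It is contractible and separates $w_2$ from $w_4$, contrary to 4-connectivity. So $x$ shares faces with at most three ports of $F$. By (S3), it shares at most two faces with each. Hence $x$ lies on at most $6p$ of the paths. ∎

Form a drawn graph $\Gamma^+$ as follows. In each marked face, add a *hub* adjacent to all its ports. In every other face that has a port, join one port to all nodes of the face. Every vertex of $R$ now has a neighbouring port. The *border* consists of $R$ and all ports.

Call a piece *inner* if it has a neighbour in $X\setminus R$. By (F1) and (F3), a link that meets $X\setminus R$ is a clique of at most three nodes. Let $V_0$ consist of $X$ and the vertices of the inner pieces, and put
$$G^*=G[V_0]\ \cup\ \Gamma^+[\text{border}\cup\text{hubs}].$$
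For an inner piece $C$, the notation $N(C)$ refers to $G^*$.

Take a walk in $G^*$ with ends in $V(\Gamma^+)$. Skipping its vertices in inner pieces gives a walk in $\Gamma^+$, its *shadow*. The definitions and (C2) give two properties.

- **(P1)** Each vertex of $V_0\setminus R$ has the same neighbours in $G^*$ as in $G-A$, and they all lie in $V_0$.
- **(P2)** For every $T\subseteq X$, each walk in $\Gamma^+-T$ is the shadow of a walk in $G^*-T$. In particular, $G^*$ is connected.

### 4.2 Probes

We grow a set $U\subseteq V(G^*)$, starting with the hubs. A component of $G^*-U$ is *outer* if it meets the border, and its vertices are then also called outer. Let $\overline U$ be the set of all vertices of $G^*$ that are not outer. It contains $U$ and grows with $U$.

For an outer vertex $x$, choose a nearest border vertex $w$ in $G^*-U$ and a shortest path to it. Extend this path to a hub, through a neighbouring port if $w\in R$. Call the resulting path $\pi_x$. All nodes on $\pi_x$ are outer.

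To *probe* $x$ is to add to $U$ the vertices of $\pi_x$ and of **all** shortest $x$–$w$ paths in $G^*-U$. Several vertices may be probed at once, with respect to the same $U$.

Put $U_1=(U\cap V_0)\setminus R$. Let $M$ be the union of $U_1$ and the non-outer components of $G^*-U$ that have a neighbour in $U_1$. Then $M\subseteq V_0\setminus R$, and every vertex of $N(M)$ is outer or lies in $U\cap R$.

**Lemma 9.** After boundedly many probes, $U\cap R$ is bounded and $M$ is definable. Only boundedly many outer components $K$ meet $V_0$, and for each there is a definable set $K'\subseteq V(G)\setminus A$ with $K'\cap V_0=K\cap V_0$.

*Proof.* A probe adds at most two border vertices. If $x\in V_0$, then by (P1) its shortest $x$–$w$ paths are exactly those of $G-A-(U\cap V_0)$. Their union is defined by $d(x,y)+d(y,w)=d(x,w)$. Probing a port adds nothing to $V_0\cap U$. By Lemma 3, the set $U\cap V_0$ is definable. Hence so is the graph
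$$G'=G-A-(U\cap V_0)-\lambda(\text{ports in }U).$$

*Only boundedly many components of $G'$ meet $R$.* Let $yz$ be a rim edge with $y,z\notin U$. By (C2), its ends are connected in $G'$, unless they lie in $N(C)$ for an inner piece $C$ that meets $U$. If $C$ contained no probed vertex, an added path would enter and leave $C$. Two vertices of $N(C)$ would then lie in $U$, which is impossible as $|N(C)|\le3$. So there are at most three exceptional rim edges per probe. Deleting them and $U\cap R$ from the rim leaves boundedly many components, by Lemma 8.

*Vertices of $V_0$ that are connected in $G'$ are connected in $G^*-U$.* It suffices to consider a path whose ends are in $V_0$ and whose interior is nonempty and outside $V_0$. Its ends are in $R$, by (P1). Each interior vertex in $Y$ is carried by a connected set of ports, none of them in $U$. Consecutive vertices of $Y$ on the path lie in a common link, so their carrier sets meet or are adjacent. This gives a walk through the border that avoids $U$.

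Now take as parameters one vertex from each component of $G'$ that meets $R$. Let $K'$ be the union of the components of $G'$ that meet $K\cap R$. The previous paragraph gives $K'\cap V_0\subseteq K$. Conversely, each vertex of $K\cap V_0$ reaches $K\cap R$ in $G'$, by (P1).

Finally, (P1) shows that $M$ is the union of $U_1$ and those components of $G'$ that avoid $R$ and have a neighbour in $U_1$. So $M$ is definable. ∎

### 4.3 A few probes give robust connectivity

**Lemma 10.** Let $\widetilde G$ be $G^*$ or a double cover of it, and let $a\ne b$ be vertices lying over $U$. Suppose $a$ and $b$ cannot be separated by fewer than $r$ lifts of nodes other than $a,b$. Then, after $O(rp)$ probes, there are $r$ paths from $a$ to $b$ lying over $\overline U$, no two of which share a lift of a node as an internal vertex.

*Proof.* Give capacity one to the lifts of nodes other than $a,b$. Give infinite capacity to all other vertices and to all edges. Suppose we have an integral flow of value less than $r$ over $\overline U$. By max-flow min-cut, it has an augmenting path in $\widetilde G$.

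No flow passes over outer vertices. So each lift of a path $\pi_x$ can be traversed in both directions in the residual network. Whenever the augmenting path visits a lift of an outer vertex $x$, insert a round trip to a lifted hub along the lift of $\pi_x$.

Split the resulting walk at its visits to lifted hubs. Each segment lies over $\overline U$, apart from at most two lifted paths $\pi_x$. Delete closed subwalks until each of the at most $2p$ lifted hubs is visited at most once. At most $2p+1$ segments remain. Probing at most $4p+2$ vertices therefore puts an augmenting walk over $\overline U$. Augment the flow and repeat. ∎

Each $\alpha\in H^1(\Sigma;\mathbb F_2)$ defines a double cover of $G^*$ as follows. Represent $\alpha$ by labels in $\mathbb F_2$ on the edges of $\Gamma^+$. Map each inner piece to one of its neighbours and pull the labels back, giving label zero to collapsed edges. In the cover, edges with label one switch sheets. Triangles of $\Gamma$ are contractible, so a closed walk switches sheets exactly when $\alpha$ is one on its shadow. Call such a walk *$\alpha$-odd*.

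Let $P$ and $v$ be as in Proposition 7, and let $w\in R$ be the other end of $P$. We may assume $v\notin R$. Fix a hub $o$, and put $t=2g+2$.

**Lemma 11.** Boundedly many probes give a set $U\supseteq V(P)$ with these properties.

1. For every node $z$, each vertex of $\{v,w\}\setminus\{z\}$ is connected to $o$ in $G^*[\overline U]-z$.
2. For every set $T$ of at most $t$ nodes and every $\alpha\ne0$, there is an $\alpha$-odd closed walk at $o$ in $G^*[\overline U]-T$.

*Proof.* First probe $v$, using $w$ as its nearest border vertex. This puts $P$ in $U$. By (C1) and (P2), Lemma 10 applies with $r=2$ to the pairs $v,o$ and $w,o$. This gives property 1.

Say that $T\subseteq X$ *kills* $\alpha$ if $G^*[\overline U]-T$ has no $\alpha$-odd closed walk at $o$. Call $\alpha$ *weak* if some set of at most $t$ nodes kills it. Further probes create no new weak classes. If $T$ kills $\alpha$ and $T'$ kills $\alpha'$, then $T\cup T'$ kills $\alpha+\alpha'$. Hence every class in the span of the weak classes is killed by at most $gt$ nodes.

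Suppose some $\alpha\ne0$ is weak. Since $2gt\le s$, conditions (C4), (S2) and (P2) give an $\alpha$-odd closed walk at $o$ in $G^*-T$ for every set $T$ of at most $2gt$ nodes. So Lemma 10 applies to the two lifts of $o$ in the cover defined by $\alpha$, with $r=2gt+1$.

After these probes, the lifts of any $gt$ nodes miss one of the $r$ paths. Thus no $gt$ nodes kill $\alpha$, and $\alpha$ has left the span of the weak classes. After at most $g$ repetitions, that span is zero. ∎

### 4.4 Proof of Proposition 7

Fix $U$ as in Lemma 11. Let $L$ be the principal submatrix on $M$ of the Laplacian of $G^*$. It is positive definite, since $G^*$ is connected and $M\ne V(G^*)$. By (P1), it is also the corresponding submatrix for $G-A$. Put $\Phi=L^{-1}$.

An *electrode* is an outer component or a singleton from $U\cap R$. The *signature* of $x\in M$ consists of $\Phi(x,x)$ and, for each electrode $K$, the number
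$$\sum_{y\in M}\Phi(x,y)\,|N_{G^*}(y)\cap K|.$$
By Lemmas 3 and 9, the sets of vertices with a given signature are all definable over one tuple. Every node of $P$ other than $w$ lies in $M$. So it suffices to show that such a node $u$ shares its signature with no other $u'\in M$. Suppose that it does.

**The potential.** Put $\varphi=\Phi(e_u-e_{u'})$ on $M$, and $\varphi=0$ elsewhere. Positive definiteness gives $\varphi(u)>\varphi(u')$. Equality of the diagonal entries gives $\varphi(u)=-\varphi(u')$. Hence $\varphi(u)>0>\varphi(u')$.

Contract each outer component of $G^*$ to one vertex, keeping parallel edges, and give every edge conductance one. Write $\Delta$ for the Laplacian of this network. The signatures agree, so the net current into each electrode is zero. Therefore
$$\Delta\varphi=e_u-e_{u'}\tag{1}$$
holds on the whole network.

Eliminate all uncontracted vertices of inner pieces, except $u'$, by star–mesh transformations. Such a transformation deletes a vertex $z$ and adds conductance $c_{xz}c_{yz}/\sum_a c_{az}$ between any two of its neighbours $x,y$. Since $\Delta\varphi(z)=0$, it preserves (1). Call the resulting connected network $J$. Two vertices are adjacent in $J$ exactly when they were joined by a path all of whose internal vertices were eliminated.

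**$J$ is a minor of a graph drawn in $\Sigma$.** If $u'$ is a node, put $\Gamma'=\Gamma^+$. If $u'$ lies in an inner piece $C$, obtain $\Gamma'$ from $\Gamma^+$ by adding $u'$ adjacent to $N(C)$. This can be drawn in $\Sigma$, because $N(C)$ is a vertex, an edge or a facial triangle.

Represent a contracted component $K$ by the branch set $K\cap V(\Gamma^+)$, which is connected by taking shadows. Represent every other vertex of $J$ by itself. Each edge of $J$ comes from an edge of $\Gamma^+$ or from a single inner piece $C$. An outer component that meets $C$ also meets the clique $N(C)$. So the branch sets of adjacent vertices are adjacent in $\Gamma'$.

**A small separator.** Let $J_+$ and $J_-$ be the sets where $\varphi$ is positive and negative. The sum of $\Delta\varphi$ over a component of $J[J_+]$ is the current leaving that component, which is positive. By (1), the component contains $u$. So $J_+$ is connected, and likewise $J_-$.

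Let $S$ be the set of vertices of value zero that have a neighbour of nonzero value. By (1), every vertex of $S$ has neighbours in both $J_+$ and $J_-$. No hub or uncontracted port is in $S$, since all its neighbours are hubs, border vertices or contracted components.

Let $\Omega$ be the component of $J-S$ containing $o$, and put $T=N_J(\Omega)\subseteq S$. The potential vanishes on $\Omega$. The sets $\Omega,J_+,J_-$ and the vertices of $T$ form a $K_{3,|T|}$ minor. By (S4), $|T|\le t$.

The set $T$ consists of contracted components and a set $T_0$ of nodes. Consequently:

$(\ast)$ If a walk in $G^*[\overline U]-T_0$ starts at $o$, all its uneliminated vertices lie in $\Omega$.

**The separator has at least three vertices.** Suppose $|T|\le2$. Since $\varphi(u)>0$, we have $u\notin\Omega\cup T$.

If $T=T_0$, then (C1) and (P2) connect $o$ to $u$ in $G^*-T$, and hence in $J-T$. This is impossible.

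Otherwise $|T_0|\le1$. One of the two subpaths of $P$ from $u$ to $v$ and from $u$ to $w$ avoids $T_0$. By Lemma 11(1), it extends to a walk to $o$ in $G^*[\overline U]-T_0$. This contradicts $(\ast)$. So $|T|\ge3$.

**The contradiction.** Let $\Omega'$ be the connected subgraph of $\Gamma'$ induced by the branch sets of $\Omega$. By Lemma 11(2) and $(\ast)$, no nonzero cohomology class vanishes on all cycles of $\Omega'$. So $\Omega'$ is cellular, by (S2).

The branch sets of $J_+\cup J_-\cup T$ have a connected union disjoint from $\Omega'$. This union lies in one face of $\Omega'$, which is an open disc. Collapse the complement of that disc to a point. The result is a sphere, in which this point, $J_+$, $J_-$ and three vertices of $T$ give a $K_{3,3}$ minor. This is impossible, which proves Proposition 7. ∎

## 5. Proof of Theorem 1

**Proposition 12.** There is a bounded $b$ with the following property. For every $K_h$-minor-free $G$ and every $Z\subseteq V(G)$, there are a set $W\subseteq V(G)$ and a tree decomposition of $G[W]$ with pinned bags such that, for each component $C$ of $G-W$:

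- $|C\cap Z|\le|Z|/2$;
- $|N(C)|\le b$, and $N(C)$ lies in a bag.

*Proof.* Take the frame of Lemma 6, and put $W=A\cup Y$. The two size bounds follow from (F4) and (F3). If $|V(\Gamma)|\le4$, use a single bag. Otherwise the frame is clean, and we use the tree–cotree construction (see [Ep, DMW]).

Fix a breadth-first forest in $G-A$ rooted at $R$. By (P1) and (P2), it contains every node. Let $P_v$ be its path from a node $v$ to $R$. Define a spanning forest $\mathcal F$ of $\Gamma^+$, rooted at the hubs, as follows.

- The parent of a port is its hub.
- The parent of a node in $R$ is a neighbouring port.
- The parent of any other node $v$ is the next node on $P_v$.

The path in $\mathcal F$ from a node $v$ to its root consists of $V(P_v)\cap X$, one port and one hub.

Triangulate $\Gamma^+$, allowing parallel edges. Extend $\mathcal F$ by $p-1$ edges to a spanning tree. Choose a spanning tree $\mathcal T$ of the dual graph that crosses no edge of this tree. By Euler's formula, exactly $g$ edges belong to neither tree. Call these $g$ edges and the $p-1$ added edges *special*. Give each triangle the bag formed by the root paths in $\mathcal F$ of its three corners and of all ends of special edges.

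These bags form a tree decomposition of $\Gamma^+$ over $\mathcal T$. Every edge lies in a bag. To check connectivity, let $\mathcal F_x$ be the subtree of $\mathcal F$ consisting of $x$ and its descendants. If a special edge meets $\mathcal F_x$, then $x$ is in all bags. Otherwise $x$ is in exactly the bags of the triangles incident with $\mathcal F_x$. Walking around $\mathcal F_x$ visits these triangles cyclically. The walk crosses only edges dual to $\mathcal T$, apart from at most one crossing of the edge from $x$ to its parent. So these triangles are connected in $\mathcal T$.

In each bag, delete the hubs, replace the other vertices by their loads, and add $A$. Every clique of $\Gamma$ lay in a bag. So (F2) and (F3) give a tree decomposition of $G[W]$ in which each $N(C)$ lies in a bag. Each bag is the union of a bounded set and boundedly many sets $V(P_v)\cap X$. It is pinned by Proposition 7. ∎

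We finish with the usual local-to-global induction of Robertson and Seymour (see [DKMW]). Put $m=2b+2$ and fix $G$.

**Claim.** If $C\subseteq V(G)$ is connected and $|N(C)|<m$, then $G_C=G[C\cup N(C)]$ has a tree decomposition whose bags are pinned in $G$ and one of whose bags contains $N(C)$.

We use induction on $|C|$. Choose $x\in C$ and put $Z=N(C)\cup\{x\}$. Apply Proposition 12 to $G_C$ and $Z$, and add $Z$ to every bag. The set $V(G_C)$ is definable directly in $G$ from the at most $m$ vertices of $Z$. So these bags are pinned in $G$, with a bound that does not depend on the depth of the induction.

Let $D$ be a component of $G_C-W-Z$. It is a proper subset of $C$, and it lies in a component $D'$ of $G_C-W$. Hence
$$N_G(D)\subseteq N_{G_C}(D')\cup(Z\cap D').$$
This set lies in a bag and has size at most $b+m/2<m$. Attach to that bag the decomposition of $G_D$ given by induction, at its bag containing $N_G(D)$. Doing so for every $D$ proves the claim.

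Applying the claim to the components of $G$ gives a tree decomposition of $G$ with $h^{O(1)}$-pinned bags. Proposition 4 now proves Theorem 1. ∎

## 6. Proof of Theorem 2

For fixed dimension, a round of WL can be computed in logspace-uniform $\mathsf{TC}^0$ [GV]. So Theorem 1 puts isomorphism in $\mathsf{TC}^1$. Only one of the two input graphs needs to exclude $K_h$.

For canonization we recurse on balanced separators, in the spirit of [KV]. Let $c=c(h)$ be such that the bags above are $c$-pinned. Run WL with a sufficiently large constant dimension for $O(\log n)$ rounds. In each round, name the colours by lexicographic rank, so that the names are isomorphism-invariant. Theorem 1, applied with a tuple individualized, shows that $c$-tuples of equal colour lie in the same orbit of $\operatorname{Aut}(G)$.

For a $c$-tuple $\bar a$, let $S(\bar a)$ be the set of vertices $y$ such that no other $(\bar a,y')$ has the colour of $(\bar a,y)$. Call $\bar a$ *good* if every component of $G-S(\bar a)$ has at most $n/2$ vertices. Some bag of our decomposition leaves only such components, and that bag is pinned. So a good tuple exists.

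The algorithm is as follows.

1. Choose a good tuple $\bar a$ of least colour, breaking ties by input order. Order $S(\bar a)$ by the colours of the tuples $(\bar a,y)$.
2. Recolour each other vertex by its old colour and the set of positions of its neighbours in $S(\bar a)$. Replace these colours by their lexicographic ranks.
3. Recursively label all coloured components of $G-S(\bar a)$ in parallel.
4. List $S(\bar a)$ first, followed by the components sorted by canonical form.

Any two choices in step 1 differ by an automorphism. Components tied in step 4 are isomorphic together with their attachments to $S(\bar a)$. By induction, the relabelled graph depends only on the isomorphism type of $G$.

The recursion has $O(\log n)$ levels. The subproblems on one level are vertex-disjoint, so there are at most $n$ of them. Each requires WL, connected components and sorting, all of which are in $\mathsf{TC}^1$. The whole circuit has polynomial size and depth $O(\log^2 n)$. ∎
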